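\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\bgot}{\mathfrak b}
\newcommand{\agot}{\mathfrak a}
\newcommand{\lgot}{\mathfrak l}
\newcommand{\cgot}{\mathfrak c}
\newcommand{\sgot}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\f}{\mathfrak f}
\newcommand{\m}{\mathfrak m}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Fc}{\mathcal F}
\newcommand{\U}{\mathrm U}
\newcommand{\Op}{\widetilde{\mathrm{Op}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
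\newcommand{\Th}{\Theta}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\di}{\partial}
\newcommand{\ot}{\otimes}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\bf The Feigin--Frenkel isomorphism over the integers\\ and in bad characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the affine vertex algebra at the critical level over a commutative ring,
for a split reductive group with simply connected derived group. We prove that the
Harish-Chandra homomorphism identifies the invariants of the arc group with the functions
on opers for the Langlands dual group. The ring is arbitrary, except that $2$ must not be a
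zero divisor in types $F_4$ and $G_2$. In particular, the Feigin--Frenkel isomorphism holds
over $\ZZ$ in all types. We also show that in characteristic two there are Segal--Sugawara
vectors which do not lift to characteristic zero, and invariant polynomials which are not
symbols of Segal--Sugawara vectors.
\end{abstract}

\section{Introduction}

In a recent paper \cite{mnr}, Molev, Nurcombe and Ragoucy found the Harish-Chandra images of a
family of Segal--Sugawara vectors for the orthosymplectic Lie superalgebras. Their calculation
uses a symmetrizer which has poles at certain values of the rank. The images have no such poles,
and this allows the exceptional values to be reached by extrapolation from the generic ones.
Here we apply this idea with the characteristic of the ground field in the role of the rank.

Let $\g$ be the Lie algebra of a complex reductive group $G$, and let $V(\g)$ be its affine vertex algebra
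at the critical level. The centre $\z(\widehat\g)$ of $V(\g)$ consists of the invariants of the
arc group $G[[t]]$. By the theorem of Feigin and Frenkel \cite{ff}, there is an isomorphism
\begin{equation}\label{ffiso}
\z(\widehat\g)\cong\Wc(\check G),
\end{equation}
where $\Wc(\check G)$ is the algebra of functions on opers on the formal disc for the Langlands dual group;
see \cite{f}. Both sides are algebras of invariants of group schemes defined over $\ZZ$. So one
can ask whether \eqref{ffiso} is defined over $\ZZ$, and whether it holds in every characteristic $p$.

The modular theory was initiated by Arakawa and Wang \cite{aw}. Arakawa, Topley and Villarreal \cite{atv}
proved that the $G[[t]]$-invariants form a polynomial algebra when $p$ exceeds the Coxeter number in the classical types, and
when $p$ is large in the exceptional types. They reduced known generators modulo $p$; as they note, this also works for
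$\mathfrak{sl}_N$ with $p\nmid N$ and for $G_2$ with $p>3$.
More recently, Dhillon and Losev \cite{dl} described the invariants at all levels in terms of opers,
for $p$ greater than the Coxeter number. To our knowledge, no version of \eqref{ffiso} has been available for the bad primes or over $\ZZ$.

In this paper we prove \eqref{ffiso} over an arbitrary commutative ring, for all split reductive
groups with simply connected derived group (Theorem~\ref{thm:main}). There is one restriction: in types $F_4$
and $G_2$ we need $2$ not to be a zero divisor. Thus the theorem holds over $\ZZ$ in all types, over every
field of odd characteristic in all types, and in characteristic two for the classical groups and for $E_6$, $E_7$, $E_8$.
The cases of $F_4$ and $G_2$ in characteristic two remain open. We consider only the critical level and the
invariants of the group, and we do not discuss the $p$-centre.

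At the bad primes the two sides of \eqref{ffiso} need not be reductions of their characteristic zero counterparts.
For instance, $E_8$ acquires a cubic Segal--Sugawara vector in characteristic two (Proposition~\ref{prop:cubic}).
Moreover, the usual form of the Feigin--Frenkel theorem, which says that every invariant polynomial
can be quantized, becomes false (Proposition~\ref{prop:anom}). It is the description by opers that survives.

The proof has two parts. First we show that a Segal--Sugawara vector has no denominators other than those of its Harish-Chandra
image. As in \cite{mnr}, this extends the answer from the generic point to the special points, here of $\operatorname{Spec}\ZZ$.
It gives the theorem over $\ZZ$, and over all rings for a short list of groups. Then we reduce the general case to this list by
an argument in codimension two. For a different use of interpolation in the Feigin--Frenkel theorem, see \cite{ri}.

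Several ingredients have a long history. Reduction to Levi subgroups by Wakimoto realizations is the original route to
\eqref{ffiso}; see \cite{f}, and the appendix of \cite{afo} for a rank one reduction valid at special levels.
These realizations were brought to positive characteristic in \cite{aw}. Our geometric lemma is a version for arc spaces
of the proof of the Chevalley restriction theorem in \cite{ss}. The slices we use are those of Kostant \cite{k} and of
Drinfeld and Sokolov \cite{ds}; their arithmetic goes back to \cite{sp}, and their use for arc spaces to \cite{bd}.

\section{Main theorem}

\subsection{Notation and definitions}

Throughout, $G$ is a split connected reductive group scheme over $\ZZ$ whose derived group is simply connected.
Fix a split maximal torus $T$ and opposite Borel subgroups $B_\pm=TN_\pm$, so that
$\g=\n_-\oplus\h\oplus\n_+$. We identify $\h$ with the cocharacter lattice of $T$ and $\h^*$ with the character lattice.
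Let $\De$ be the root system, $\al_i$ $(i\in I)$ the simple roots, and $W$ the Weyl group.
We use a Chevalley basis with root vectors $e_\al$, coroots $h_\al\in\h$, and $h_i=h_{\al_i}$.
Our assumption on $G$ means that the coroots span a direct summand of $\h$. In particular, they are nonzero
in every characteristic. We say that $G$ has \emph{connected centre} if the roots span a direct summand of $\h^*$.
Both properties pass to Levi subgroups.

The Langlands dual group $\check G$ has Cartan subalgebra $\h^*$, roots $h_\al$ and coroots $\al$. The objects attached to it carry a check.
We write $\g=\bigoplus\g_j$ and $\check\g=\bigoplus\check\g_j$ for the gradings by height, and $p_{-1}\in\check\g_{-1}$
for the sum of the negative simple root vectors.

For an affine scheme $Y$, let $JY$ be its arc scheme and $J_mY$ its scheme of $m$-jets, so that $JY(A)=Y(A[[t]])$.
A subscript $R$ on a module denotes extension of scalars to a commutative ring $R$.
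Invariants are always taken in the sense of group schemes.

\subsection{Segal--Sugawara vectors}

Let $\kappa$ be $-1/2$ times the Killing form; it takes integer values on $\g$.
The central extension $\widehat\g$ of $\g((t))$ is defined by the cocycle $\Res\kappa(x',y)$, and we write $x[r]=xt^r$.
The \emph{vacuum module at the critical level} $V(\g)$ is induced from the trivial $\g[[t]]$-module, with the
central element acting as $1$. It is a vertex algebra over $\ZZ$, which we identify with $\U(t^{-1}\g[t^{-1}])$ as a $\ZZ$-module.
It is graded by the \emph{weight}, where $x[-r]$ has weight $r$, and it has translation operators $\di^{(r)}$, the divided powers of $\di$.

The group scheme $JG$ acts on $\widehat\g$ by
\[
g\cdot x=\Ad(g)x+\Res\kappa(g^{-1}g',x),
\]
and hence it acts on $V(\g)$. We set
\[
\z_R(\widehat\g)=\big(V(\g)_R\big)^{JG}
\]
and call the elements of this commutative algebra \emph{Segal--Sugawara vectors}. If $R$ contains $\QQ$, this is the centre of $V(\g)_R$.
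In positive characteristic it is known as the Harish-Chandra centre.

For the Poincar\'e--Birkhoff--Witt filtration we have a $JG$-equivariant identification $\gr V(\g)=\Oc(J\g^*)$.
Here $x[-r-1]$ corresponds to the coefficient of $t^r$ in $\langle\xi(t),x\rangle$. The image of a vector in
$\gr V(\g)$ is called its \emph{symbol}.

\subsection{Harish-Chandra homomorphism and opers}

Set $\Pi=\mathrm S(t^{-1}\h[t^{-1}])=\Oc(J\h^*)$. Following the conventions of \cite[Sec.~2.3]{mnr}, let
$\f:V(\g)\to\Pi$ be the projection along
\[
t^{-1}\n_+[t^{-1}]\,\U(t^{-1}\g[t^{-1}])+\U(t^{-1}\g[t^{-1}])\,t^{-1}\n_-[t^{-1}].
\]
Its restriction to $\z_R(\widehat\g)$ is the \emph{Harish-Chandra homomorphism}.

Let $\Op$ be the scheme of connections $\di_t+p_{-1}+b(t)$ with $b(t)\in J\check\bgot_+$.
The group $J\check N_+$ acts on it by the gauge transformations
$\di_t+a\mapsto\di_t+\Ad(n)a-n'n^{-1}$. The quotient stack is the stack of opers on the disc, and its algebra of functions over $R$ is
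\[
\Wc_R(\check G)=\big(\Oc(\Op)_R\big)^{J\check N_+}.
\]
The gauge action need not be free in bad characteristic. We give weight $j+r+1$ to the coordinates of $b(t)$ on $\check\g_jt^r$.
Restriction to the connections $\di_t+p_{-1}-u(t)$ with $u(t)\in J\h^*$ defines the
\emph{Miura homomorphism} $\m:\Wc_R(\check G)\to\Pi_R$.

\begin{thm}\label{thm:main}
Let $R$ be a commutative ring. If $G$ has a simple factor of type $F_4$ or $G_2$, suppose that $2$ is not a zero divisor in $R$.
Then the homomorphisms
\[
\f:\z_R(\widehat\g)\to\Pi_R\qquad\text{and}\qquad\m:\Wc_R(\check G)\to\Pi_R
\]
are injective and have the same image. Hence they define an isomorphism of graded algebras
$\z_R(\widehat\g)\cong\Wc_R(\check G)$ which commutes with the translation operators.
\end{thm}

For $R=\CC$, and therefore for $R=\QQ$, this is the Feigin--Frenkel theorem; see \cite[Ch.~8]{f} and \cite[Sec.~13.1]{m}.
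We will use that case. The proof of Theorem~\ref{thm:main} occupies Section~\ref{sec:proof}. We first draw some consequences in
Sections~\ref{sec:int} and \ref{sec:two}.

\section{Integral Segal--Sugawara vectors}\label{sec:int}

\begin{cor}\label{cor:int}
In all types we have $\z_\ZZ(\widehat\g)\cong\Wc_\ZZ(\check G)$. If $\La$ is a subring of $\QQ$, then a vector
$v\in\z_\QQ(\widehat\g)$ lies in $V(\g)_\La$ if and only if $\f(v)\in\Pi_\La$.
\end{cor}

\begin{proof}
The first claim is Theorem~\ref{thm:main} for $R=\ZZ$, and the second is part of Proposition~\ref{prop:extra} below.
\end{proof}

Consider the Segal--Sugawara vectors $\Phi_k$ of \cite[Sec.~2.2]{mnr} for $\mathfrak o_M$ and $\mathfrak{sp}_{2n}$.
The formula defining them has factorials in its denominators, so it cannot be reduced modulo a small prime as it stands.

\begin{cor}
The vectors $\Phi_k$ are defined over $\ZZ$ for $G=\mathrm{Sp}_{2n}$, and over $\ZZ[1/2]$ for $G=\mathrm{Spin}_M$.
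\end{cor}

\begin{proof}
The images $\f(\Phi_k)$ are given in \cite[Theorem~2.1 and Sec.~6.4]{mnr}; for these Lie algebras they go back to \cite{mm} and \cite{m}.
They are polynomials in the variables $\mu_i[-r]$, where the $\mu_i$ are the standard diagonal basis elements. The coefficients lie
in $\ZZ$ in the symplectic case and in $\frac12\ZZ$ in the orthogonal case. The $\mu_i$ lie in $\h$ in the first case and in $\frac12\h$ in the second.
Now apply Corollary~\ref{cor:int}.
\end{proof}

\section{Simply laced groups in characteristic two}\label{sec:two}

In this section $G$ is simple, simply connected and simply laced, of rank at least two.
For each $i\in I$ choose $\om_i\in\h$ with $\langle\al_i,\om_i\rangle=1$, and set
\[
Q_i=\om_i[-1]\,(h_i-\om_i)[-1]-\om_i[-2].
\]
Let $\Wc^{(i)}_R\subset\Pi_R$ be the subalgebra generated by all $\di^{(r)}Q_i$ and all $z[-r]$ with $z\in\h$ and $\langle\al_i,z\rangle=0$.

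\begin{cor}\label{cor:rankone}
For any ring $R$, the Harish-Chandra image of $\z_R(\widehat\g)$ equals $\bigcap_{i\in I}\Wc^{(i)}_R$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, and by Proposition~\ref{prop:levi} for the family of one-element subsets of $I$, it is enough to find the
Miura image for the Levi subgroup with the simple root $\al_i$. Write a connection as $\di_t+\check f+b+q\check e$, where
$\check e,\check f$ are the root vectors and $b\in J\h^*$. The gauge transformation with parameter $x$ acts by
\begin{equation}\label{gauge}
b\mapsto b+x\al_i,\qquad q\mapsto q-x^2-x\langle b,h_i\rangle-x'.
\end{equation}
The condition $\langle b,\om_i\rangle=0$ is achieved by the unique choice $x=-\langle b,\om_i\rangle$. The invariants are therefore generated
by the Taylor coefficients of the series $\langle b,z\rangle$ and of the transformed $q$. Putting $b=-u$ and $q=0$ gives the generators of $\Wc^{(i)}_R$.
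\end{proof}

For the rest of this section $\kk$ is an algebraically closed field of characteristic two.

Let $G$ be of type $E_8$. Take the fundamental coweights as the $\om_i$, and write $u_i=\om_i[-1]$ and $u_i'=\om_i[-2]$.
Split $I=I_0\sqcup I_1$ so that every edge $i\sim j$ of the Dynkin diagram joins $I_0$ to $I_1$.

\begin{prop}\label{prop:cubic}
In type $E_8$, the algebra $\z_\kk(\widehat\g)$ contains a vector with the Harish-Chandra image
\[
\varphi=\sum_{i\in I_0,\ j\in I_1,\ i\sim j}\big(u_i^2u_j+u_iu_j^2+u_i'u_j\big).
\]
This vector does not belong to $\z_\ZZ(\widehat\g)\ot\kk$.
\end{prop}

\begin{proof}
Put $\sigma_i=\sum_{j\sim i}u_j$. Then $Q_i=u_i^2+u_i\sigma_i+u_i'$ and $\di Q_i=u_i'\sigma_i+u_i\,\di\sigma_i$.
The terms of $\varphi$ involving the index $i$ add up to $\sigma_iQ_i$ if $i\in I_0$, and to $\sigma_iQ_i+\di Q_i$ if $i\in I_1$.
So $\varphi\in\Wc^{(i)}_\kk$ for all $i$, and Corollary~\ref{cor:rankone} applies.
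In characteristic zero, the weight three part of the centre is spanned by the derivative of the quadratic vector.
That vector has filtration degree two, whereas $\varphi$ has degree three.
\end{proof}

\begin{prop}\label{prop:anom}
Let $G$ be of type $D_{2n}$ with $n\geqslant2$, $E_7$ or $E_8$. There is a homogeneous $G$-invariant polynomial on $\g^*_\kk$ which,
regarded as a polynomial in the variables $x[-1]$, is not the symbol of any element of $\z_\kk(\widehat\g)$.
\end{prop}

\begin{proof}
Suppose that an invariant of degree $d$, with restriction $P$ to $\h_\kk^*$, is the symbol of $v\in\z_\kk(\widehat\g)$.
We may take $v$ of weight $d$. Write $\f(v)=P+\theta+\cdots$, where $\theta$ is the part of degree $d-1$. Replacing $h[-2]$ by $dh$, we view
$\theta$ as a differential form on $\h^*_\kk$.

Put $q_i=\om_i(h_i-\om_i)$. Since $\f(v)\in\Wc^{(i)}_\kk$, we can write $P$ as a polynomial in $q_i$ and the elements $z\in\ker\al_i$, and
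\[
\theta=-\frac{\di P}{\di q_i}\,d\om_i+\theta_i,
\]
where $\theta_i$ is a form in $q_i$ and the $z$. The reflection $s_i$ fixes $q_i$ and the $z$, and takes $\om_i$ to $\om_i-h_i$.
The derivative $\di_{\al_i}$ in the direction $\al_i$ kills the $z$ and takes $q_i$ to $h_i$. Hence
$s_i\theta-\theta=(\di_{\al_i}P)\,dh_i/h_i$. Summing along a reduced decomposition of the longest element $w_0$, we get
\[
w_0\theta-\theta=D(P),\qquad\text{where}\quad D=\sum_{\al>0}\frac{dh_\al}{h_\al}\,\di_\al .
\]
In the types under consideration $w_0=-1$, which acts trivially on $\h_\kk$. So $D(P)=0$.

On the other hand, the hyperplanes $h_\al=0$ with $\al>0$ are distinct (see Sec.~\ref{subsec:gs}) and the $\di_\al$ are nonzero.
So $D$ is a nonzero derivation of $\kk(\h^*)$. This field is separable over the field of $W$-invariants, and hence $D(P)\ne0$
for some homogeneous $P\in\kk[\h^*]^W$.

It remains to extend this $P$ to an invariant on $\g^*_\kk$, which is done as in \cite{ss}.
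In the notation of the proof of Lemma~\ref{lem:geom}, the regular function $P\circ\la$ on $\overline Y$ is $W$-invariant.
So it comes from a rational function on $\g^*_\kk$. That function is regular, since $\overline Y\to\g^*_\kk$ is proper and surjective and $\g^*_\kk$ is normal.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We begin with a geometric statement which serves both sides of the isomorphism. Its first part is enough to extrapolate the
Feigin--Frenkel theorem from $\QQ$ to $\ZZ$. A dimension count then gives the theorem over all admitted rings in types $A_1$, $B_n$ and $G_2$,
provided the centre is connected. Finally, we construct integral Wakimoto homomorphisms and use the second part of the geometric
statement to reduce the other groups to these.

\subsection{Grothendieck--Springer maps}\label{subsec:gs}

We treat two cases together:
\begin{align*}
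&\text{(C)}\qquad H=G,\quad\agot=\g^*,\quad\Xc=\g^*;\\
&\text{(O)}\qquad H=\check G,\quad\agot=\check\g,\quad\Xc=p_{-1}+\check\bgot_+.
\end{align*}
In this subsection $T$, $B_\pm$ and $N_\pm$ denote the subgroups of $H$, and we label the roots of $H$ by $\De$.
In both cases the zero weight space of $\agot$ is $\h^*$, and the other weights are the roots of $H$. The root vector labelled by $\al$ takes
$\la\in\h^*$ to $\pm\langle\la,h_\al\rangle$ times a basis vector of the corresponding weight space.

For $\Th\subset I$, let $L_\Th$ be the standard Levi subgroup, $\De_\Th$ its root system, and $N^\Th$ the unipotent radical of $L_\Th B_+$.
Let $\agot_\Th$ be the sum of the weight spaces of $\agot$ whose weights are not roots of $N^\Th$. Put
\[
Y_\Th=N^\Th\times(\agot_\Th\cap\Xc),\qquad\mu_\Th:Y_\Th\to\Xc,\quad(n,a)\mapsto na,
\]
and $Y=Y_\varnothing$. The map $\mu_\varnothing$ factors as
\begin{equation}\label{factor}
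Y\to Y_\Th\to\Xc,\qquad(nn',a)\mapsto(n,n'a)\mapsto nn'a,
\end{equation}
where $n\in N^\Th$ and $n'\in N_+\cap L_\Th$. All three schemes are affine spaces of the same dimension over $\ZZ$.
Let $\la:Y\to\h^*$ take $(n,a)$ to the zero weight component of $a$.

Call two roots \emph{parallel} over a field $\kk$ if their coroots are proportional in $\h_\kk$.
Call a family $\Fc$ of subsets of $I$ \emph{admissible} over $\kk$ if it covers $I$ and every class of parallel roots is
$W$-conjugate to a subset of $\De_\Th$ for some $\Th\in\Fc$.

Any two linearly independent roots lie in a parabolic subsystem of rank two, whose coroots span a direct summand of $\h$.
In types $A_1\times A_1$ and $A_2$ the two coroots form a basis of this summand. In type $B_2$ they span a sublattice of index at most two.
Hence the classes are just the pairs $\{\pm\al\}$ in simply laced components, and also in types $C_n$ and $F_4$ when $\operatorname{char}\kk\ne2$.
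In type $C_n$ in characteristic two, the coroots $\pm\ve_i$ and $\pm\ve_i\pm\ve_j$ show that the classes are
$\{\pm2\ve_i\}$ and $\{\pm\ve_i\pm\ve_j\}$.

Define a family $\Fc_0$ component by component:
\begin{itemize}
\item in types $B_n$ $(n\geqslant2)$ and $G_2$, take the whole component;
\item in type $C_n$ $(n\geqslant3)$, take $\{1\},\dots,\{n-2\},\{n-1,n\}$;
\item in all other types, take the one-element subsets.
\end{itemize}
Then $\Fc_0$ is admissible over $\kk$ unless $\operatorname{char}\kk=2$ and there is a component of type $F_4$.
Each of its members has type $A_1$, $B_n$ or $G_2$.

\begin{lemma}\label{lem:geom}
Work over an algebraically closed field $\kk$.

{\rm(i)} Let $y\in Y$ satisfy $\langle\la(y),h_\al\rangle\ne0$ for all $\al\in\De\setminus\De_\Th$. Then $\mu_\Th$ is \'etale at the image of $y$.
The pull-back maps $\Oc(J\Xc)\to\Oc(JY_\Th)\to\Oc(JY)$ are injective.

{\rm(ii)} If $\Fc$ is admissible, then $\Oc(J\Xc)=\bigcap_{\Th\in\Fc}\Oc(JY_\Th)$ inside $\Oc(JY)$.
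\end{lemma}

\begin{proof}
(i) By $N_+$-equivariance we may take $y=(1,a)$. The map $N^\Th\times\agot_\Th\to\agot$ is \'etale at $(1,a)$ exactly when the map
$\operatorname{Lie}N^\Th\to\agot/\agot_\Th$, $x\mapsto x\cdot a$, is invertible. The latter is triangular with respect to the height,
with the diagonal entries $\pm\langle\la(y),h_\al\rangle$ for $\al>0$, $\al\notin\De_\Th$. The first claim follows by base change to $\Xc$.

Call $\la\in\h^*$ \emph{regular} if no coroot vanishes on it. Regular points exist, so both maps in \eqref{factor} are generically \'etale.
For an \'etale map $U\to U'$ we have
\begin{equation}\label{etale}
J_mU=U\times_{U'}J_mU'.
\end{equation}
So the maps induced on $m$-jets are dominant, which gives the second claim.

(ii) We may assume that $I$ is nonempty. Let $\overline Y$ be the preimage of $\Xc$ under the proper map $H\times^{B_-}\agot_\varnothing\to\agot$.
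It contains $Y$ as an open subset, and $\la$ extends to it.

In case (O) we have $\overline Y=Y$. Indeed, if $x\in\Xc$ lies in
$\Ad(n\dot w)\check\bgot_-$ with $n\in N_+$ and $w\in W$, then $\Ad(n^{-1})x$ lies in $\Xc\cap\Ad(\dot w)\check\bgot_-$.
So $w^{-1}$ keeps all negative simple roots negative, and $w=1$.
Thus in both cases $\overline Y$ is smooth and irreducible, $\la:\overline Y\to\h^*$ is smooth, and $\overline Y\to\Xc$ is proper and surjective.

\emph{The generic locus.}
By triangularity, an element of $\agot_\varnothing$ with regular zero weight component $\la$ is conjugate to $\la$ by a unique element of $N_-$.
So the regular part of $H\times^{B_-}\agot_\varnothing$ is $H/T\times\h^*_{\rm reg}$. The group $W$ acts on it freely by
$(gT,\la)\mapsto(g\dot w^{-1}T,w\la)$. The stabilizer of a regular $\la$ in $H$ has identity component $T$. Hence any element of $H$
taking one regular point of $\h^*$ to another normalizes $T$, and the fibres of $H/T\times\h^*_{\rm reg}\to\agot$ are the $W$-orbits.

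It follows that the regular part of $\overline Y$ is an \'etale $W$-torsor over a dense open subset $\Xc^\circ$ of $\Xc$.
By \eqref{etale}, the same holds for the $m$-jets. The subgroup $W_\Th$ preserves the fibres of the map to $H\times^{L_\Th B_-}\agot_\Th$, which contains $Y_\Th$.

Now let $F$ belong to the intersection in (ii). Choose $m$ so that $F\in\Oc(J_mY_\Th)$ for all $\Th\in\Fc$.
Then $F$ is invariant under all these $W_\Th$, and they generate $W$. So $F$ is a rational function on $J_m\Xc$.

Let $U\subset\Xc$ be the union of the images of the \'etale loci of the maps $\mu_\Th$ with $\Th\in\Fc$.
By \eqref{etale}, the function $F$ is regular over $U$. Since $J_m\Xc$ is an affine space bundle over $\Xc$,
it remains to show that $\Xc\setminus U$ has codimension at least two.

\emph{Codimension one.}
Let $Z\subset\Xc$ be the image of the set of $y\in\overline Y$ such that $\la(y)$ lies on two distinct hyperplanes $h_\al=0$.
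It is closed of codimension at least two. Let $x\notin Z$, and let $y\in\overline Y$ lie over $x$. The roots whose coroots vanish on $\la(y)$ form
at most one class of parallel roots. Choose $w\in W$ which moves them into $\De_\Th$ with $\Th\in\Fc$.

The closure of the graph of $w$ in $\overline Y\times_\Xc\overline Y$ projects onto the first factor, by properness.
Hence there is a point $y'\in\overline Y$ over $x$ with $\la(y')=w\la(y)$, so that
\begin{equation}\label{good}
\langle\la(y'),h_\al\rangle\ne0\qquad\text{for all}\quad\al\notin\De_\Th.
\end{equation}
In case (O) we have $y'\in Y$, so $x\in U$ by (i), and the proof is complete.

In case (C), suppose that an irreducible divisor $D$ does not meet $U$. The translates $N_+B_-\dot w$ cover $G$. So every point of $\Xc^\circ$ has a
regular preimage in $Y$, and $\Xc^\circ\subset U$. Thus $D$ is a component of the $G$-stable set $\Xc\setminus\Xc^\circ$, and so it is $G$-stable.
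Take $x\in D\setminus Z$, and let $y'$ satisfying \eqref{good} be the class of $(g,a)$. Then $a=g^{-1}x$ lies in $D$.
But $a\in U$, by (i) applied to $(1,a)$. This is a contradiction.
\end{proof}

We will use the following consequence for filtered modules. All filtrations are exhaustive and indexed by the nonnegative integers.

\begin{lemma}\label{lem:filt}
Let $A\to A_\Th\to A_\varnothing$ be maps of filtered $\ZZ$-modules, with the composition independent of $\Th$. Suppose that the associated graded maps are
$\Oc(J\Xc)\to\Oc(JY_\Th)\to\Oc(JY)$.

{\rm(i)} The maps stay injective after any extension of scalars, and their cokernels are flat.

{\rm(ii)} Let $\La$ be a subring of $\QQ$, and let $\Fc$ be admissible over all residue fields of $\La$. Then
$A_R=\bigcap_{\Th\in\Fc}(A_\Th)_R$ for every $\La$-algebra $R$.
\end{lemma}

\begin{proof}
The graded pieces are free, so passing to the associated graded modules commutes with extension of scalars.
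By induction on the filtration degree, it is enough to prove both claims for the graded modules.

Suppose that a map of flat $\La$-modules is injective over $\QQ$ and modulo every prime. Then it is injective with torsion free cokernel, and so it
stays injective after any extension of scalars. By Lemma~\ref{lem:geom}(i), this applies to the graded maps and proves (i).
By Lemma~\ref{lem:geom}(ii), it then applies to the map
\[
\Oc(JY)/\Oc(J\Xc)\to\bigoplus_{\Th\in\Fc}\Oc(JY)/\Oc(JY_\Th),
\]
which proves (ii).
\end{proof}

Opers provide the first example. Let $\Op_\Th$ be the scheme $\Op$ for the Levi subgroup $\check L_\Th$. We embed it in $\Op$ by adding the
negative simple root vectors with indices outside $\Th$. These vectors are fixed by $\check N_+\cap\check L_\Th$, so the embedding respects gauge transformations.
The gauge action then gives the maps
\begin{equation}\label{opmaps}
J\check N_+\times\Op_\varnothing\to J\check N^\Th\times\Op_\Th\to\Op.
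\end{equation}
Filter the algebras of functions as follows. All Taylor coefficients of the component of $b(t)$ in $\check\g_j$ get degree $j+1$.
All Taylor coefficients of a root coordinate of height $j$ on $\check N_+$ get degree $j$.
The component of $\Ad(n)(p_{-1}+b)$ in $\check\g_j$ is homogeneous of degree $j+1$, while that of $n'n^{-1}$ has degree $j$.
Hence Lemma~\ref{lem:filt} applies to \eqref{opmaps} in case (O).

The pull-back of $F\in\Wc_R(\check G)$ to $J\check N_+\times\Op_\varnothing$ is $1\ot\m(F)$. In particular, $\m$ is injective over every ring.

\subsection{Extrapolation argument}

\begin{prop}\label{prop:extra}
Let $\La$ be a subring of $\QQ$. If $v\in\z_\QQ(\widehat\g)$ and $\f(v)\in\Pi_\La$, then $v\in\z_\La(\widehat\g)$.
The same holds for $\Wc_\QQ(\check G)$ and $\m$. Consequently, $\f(\z_\La(\widehat\g))=\m(\Wc_\La(\check G))$.
\end{prop}

\begin{proof}
We first check that $\f$ is injective on $\z_\kk(\widehat\g)$ for any algebraically closed field $\kk$. The map $\f$ is filtered, and $\gr\f$ is
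restriction from $J\g^*$ to $J\h^*$. The action map $G\times\h^*\to\g^*$ is smooth at $(1,\la)$ for regular $\la$, so it induces dominant maps on jets.
Therefore a nonzero $JG$-invariant symbol has a nonzero restriction to $J\h^*$, as required.

Now let $n$ be the least positive integer with $nv\in V(\g)_\La$, and suppose that a prime $p$ divides $n$. Then $p$ is not invertible in $\La$.
The vector $nv$ is invariant, because $\Oc(JG)$ is flat over $\ZZ$. Its reduction modulo $p$ is a nonzero invariant whose Harish-Chandra image
is the reduction of $n\f(v)$, which is zero. This contradicts injectivity, so $n=1$.

The same argument applies to $\m$. Thus both images over $\La$ are obtained by intersecting the images over $\QQ$ with $\Pi_\La$.
The images over $\QQ$ coincide by the Feigin--Frenkel theorem.
\end{proof}

\subsection{Slices}

Let $\psi\in\g^*$ take the value $1$ on the vectors $e_{\al_i}$ and vanish on $\h$ and on all other root vectors. For $j\geqslant0$ consider the maps
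\begin{equation}\label{slicemaps}
\check\g_{j+1}\to\check\g_j,\quad x\mapsto[p_{-1},x],\qquad\text{and}\qquad
\g_{j+1}\to(\g_{-j})^*,\quad x\mapsto\psi([x,\,\cdot\,]).
\end{equation}

\begin{prop}\label{prop:slice}
Suppose that $G$ has connected centre and that $\De$ has type $A_1$, $B_n$ or $G_2$. Put $\La=\ZZ[1/2]$ in type $G_2$, and $\La=\ZZ$ otherwise.
Then for every $\La$-algebra $R$ we have
\[
\z_R(\widehat\g)=\z_\La(\widehat\g)\ot_\La R\qquad\text{and}\qquad\Wc_R(\check G)=\Wc_\La(\check G)\ot_\La R.
\]
Hence $\f(\z_R(\widehat\g))=\m(\Wc_R(\check G))$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:const} in the Appendix, the maps \eqref{slicemaps} are split injective over $\La$. Choose complements
$\check\sgot_j\subset\check\g_j$ and $\sgot_j\subset(\g_{-j})^*$ to their images, and put
$\check\sgot=\bigoplus\check\sgot_j$ and $\sgot=\bigoplus\sgot_j$. The root systems of $G$ and $\check G$ have equally many roots of each height,
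so $\check\sgot_j$ and $\sgot_j$ have equal ranks.

Consider a gauge transformation built from the root subgroups of height $j+1$, with parameter $x\in J\check\g_{j+1}$.
It adds $[x,p_{-1}]$ to the component of $b(t)$ in $\check\g_j$ and leaves the lower components unchanged. By induction on $j$, the action map
$J\check N_+\times(\di_t+p_{-1}+J\check\sgot)\to\Op$ is an isomorphism over $\La$. So $\Wc_R(\check G)=\Oc(J\check\sgot)_R$.
This is a polynomial algebra with $\operatorname{rank}\check\sgot_j$ generators of weight $j+r$ for each $j\geqslant0$ and $r\geqslant1$.
Let $c_d$ be the rank of its part of weight $d$. By Proposition~\ref{prop:extra}, the part of weight $d$ in $\z_\La(\widehat\g)$ also has rank $c_d$.

Let $\kk$ be an algebraically closed field over $\La$. The differential of $G\times(\psi+\sgot)\to\g^*$ at $(1,\psi)$ is surjective.
Indeed, its image contains $(\g_{-j})^*$ by the choice of $\sgot_j$, and it contains $(\g_{j+1})^*$ because the transpose of the second map in
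\eqref{slicemaps} is surjective. Hence restriction embeds $\Oc(J\g^*)^{JG}$ into $\Oc(\psi+J\sgot)$.

Give $x[-r]$ with $x\in\g_{-j}$ the new weight $j+r$. This does not change the weights of $T$-invariants. It gives $e_{\al_i}[-1]$ weight zero,
so the restriction map is homogeneous. Passing to symbols, we find that the part of weight $d$ in $\z_\kk(\widehat\g)$ has dimension at most $c_d$.

The invariants of weight $d$ are the kernel of a map between free $\La$-modules of finite rank, given by the coaction. We have shown that the dimension of this kernel
does not increase modulo any prime. So all nonzero elementary divisors of the map are units, and the kernel commutes with extension of scalars.
The last claim now follows from Proposition~\ref{prop:extra}.
\end{proof}

\subsection{Integral Wakimoto homomorphisms}

Fix $\Th\subset I$ and write $L=L_\Th$, $N=N^\Th$, $P=LN$ for the subgroups of $G$, with the Lie algebras $\lgot$ and $\n$.
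The group $P$ acts on $N=P/L$. Consider the vertex algebra of chiral differential operators on $N$,
\[
M_\Th=\U(\n((t)))\ot_{\U(\n[[t]])}\Oc(JN)\cong\U(t^{-1}\n[t^{-1}])\ot\Oc(JN).
\]
It is the universal vertex algebra generated by the commutative algebra $\Oc(N)$ in weight zero and by currents $x\in\n$ of level zero and weight one,
subject to $x_{(0)}F=xF$ for $F\in\Oc(N)$. Over $\CC$ it is the $\beta\gamma$-system of \cite{f}, written without coordinates.

Set $A_\Th=M_\Th\ot V(\lgot)$, where $V(\lgot)$ is taken at the critical level of $\lgot$. In particular, $A_\varnothing=M_\varnothing\ot\Pi$.
The group $JP$ acts on $M_\Th$ through its actions on $\n((t))$ and $JN$, and it acts on $V(\lgot)$ through $JL$.

Filter $A_\Th$ by giving degree zero to $\Oc(N)$ and degree one to the currents of $\n$ and $\lgot$. Then $\gr A_\Th=\Oc(JY_\Th)$ in case (C).
Here $F\in\Oc(N)$, $x\in\n$ and $y\in\lgot$ correspond to the functions $F(n)$, $\langle na,x\rangle$ and $\langle a,y\rangle$ of $(n,a)\in Y_\Th$.
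The elements of weight one and degree zero are the differential forms $\omega=\sum F\,\di F'$ on $N$. For $e\in\n$ we have
\begin{equation}\label{contr}
e_{(1)}\omega=\sum F\cdot(eF'),
\end{equation}
the contraction of $\omega$ with the vector field of $e$. The vector fields attached to a basis of $\n$ form a basis of all vector fields on $N$ over $\ZZ$.

We use the following result of Feigin and Frenkel; see \cite[Theorems~6.2.1 and 6.3.1]{f}.
\emph{Over $\CC$ there is a homomorphism of vertex algebras $w_\Th:V(\g)\to A_\Th$ which preserves the weight, takes $x\in\n$ to $x\ot1$, and takes any
$x\in\g$ to an element with the symbol $(n,a)\mapsto\langle na,x\rangle$.}
Here $x$ stands for the vector $x[-1]$. It follows that $w_\Th$ is filtered and that $\gr w_\Th$ is the pull-back along $J\mu_\Th$.
In characteristic zero, part (iii) of the next lemma is also known; cf. \cite{g}.

\begin{lemma}\label{lem:wak}
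{\rm(i)} The homomorphism $w_\Th$ is defined over $\ZZ$.

{\rm(ii)} It is $JP$-equivariant.

{\rm(iii)} Let $M^L_\varnothing$ and $w^L_\varnothing$ denote $M_\varnothing$ and $w_\varnothing$ for the group $L$. There is a filtered isomorphism
$M_\varnothing\cong M_\Th\ot M^L_\varnothing$ over $\ZZ$ such that $w_\varnothing=(\mathrm{id}\ot w^L_\varnothing)\circ w_\Th$.
The resulting maps $V(\g)\to A_\Th\to A_\varnothing$ satisfy the assumptions of Lemma~\ref{lem:filt}.
\end{lemma}

\begin{proof}
(i) Let $x\in\g$. The symbol of $w_\Th(x)$ is integral, so $w_\Th(x)=x^\circ+\omega$, where $x^\circ$ is integral and $\omega$ is a differential form.
For $e\in\n$ we have $e_{(1)}w_\Th(x)=\kappa(e,x)$, and hence $e_{(1)}\omega=\kappa(e,x)-e_{(1)}x^\circ$ is integral.
By \eqref{contr}, the form $\omega$ is integral. This suffices, since $\g$ generates $V(\g)$.

(ii) All modules involved, and $\Oc(JP)$, are flat over $\ZZ$, and $JP$ is connected. So it is enough to check equivariance over $\CC$ for the Lie algebra
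$(\n\oplus\lgot)[t]$. For $\n[t]$ it is clear.

For $y\in\lgot$ we have $\Ad(n^{-1})y-y\in\n$. Therefore
\begin{equation}\label{cy}
w_\Th(y)=c_y\ot1+1\ot y,
\end{equation}
where the symbol of $c_y\in M_\Th$ is the vector field by which $y$ acts on $N=P/L$.
So for $r\geqslant0$ the operator $(c_y)_{(r)}$ acts on $\Oc(JN)$ as $yt^r$ does. Moreover, $[(c_y)_{(r)},x_{(s)}]=[y,x]_{(r+s)}$ for $x\in\n$, because $w_\Th$
is a homomorphism and $\kappa(\lgot,\n)=0$. These two properties determine the action of $yt^r$ on $M_\Th$, and (ii) follows.

(iii) Put $w'=(\mathrm{id}\ot w^L_\varnothing)\circ w_\Th$. Use the map $(nn',a)\mapsto(n,n'a)$ of \eqref{factor} to identify
$\gr(M_\Th\ot M^L_\varnothing\ot\Pi)$ with $\Oc(JY)$. The symbol of $w'(x)$ is then $\langle nn'a,x\rangle$ for every $x\in\g$.

By \eqref{cy}, the currents $w'(x)$ with $x\in\n_+$ lie in $M_\Th\ot M^L_\varnothing$. They have level zero, and their symbols show that they act on
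$\Oc(N)\ot\Oc(N_+\cap L)=\Oc(N_+)$ by left translations. We thus get a homomorphism $M_\varnothing\to M_\Th\ot M^L_\varnothing$ over $\ZZ$.
It is the identity on the associated graded algebras, so it is an isomorphism.

Now $w'$ and $w_\varnothing$ agree on $\n_+$ and give the same symbols. For $x\in\g$, the difference $\omega=w'(x)-w_\varnothing(x)$ is a differential form,
and $e_{(1)}\omega=\kappa(e,x)-\kappa(e,x)=0$ for all $e\in\n_+$. So $\omega=0$ by \eqref{contr}.
\end{proof}

Let $\nu$ be the sum of the coroots of the roots of $N$. This cocharacter is central in $L$ and positive on the roots of $N$.

\begin{lemma}\label{lem:inv}
Let $R$ be any commutative ring.

{\rm(i)} An element of $(A_\Th)_R$ which is invariant under $JN$ and $\nu$ lies in $1\ot V(\lgot)_R$.

{\rm(ii)} If $v\in V(\g)_R$ and $w_\varnothing(v)=1\ot\varphi$, then $\varphi=\f(v)$.

In particular, $w_\varnothing(v)=1\ot\f(v)$ for $v\in\z_R(\widehat\g)$, and $\f$ is injective on $\z_R(\widehat\g)$.
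\end{lemma}

\begin{proof}
(i) We have $Y_\Th=N\times\n^*\times\lgot^*$, with $N$ acting on the first factor. The symbol of our element does not depend on $JN$.
It has $\nu$-weight zero, so it does not depend on $J\n^*$ either. Subtract an element of $1\ot V(\lgot)_R$ with the same symbol, and use induction on the degree.

(ii) Let $\epsilon:M_\varnothing\to\ZZ$ vanish in positive weights and be given on $\Oc(N_+)$ by evaluation at the identity.
We show that $(\epsilon\ot\mathrm{id})\circ w_\varnothing=\f$.
For $r>0$, $x\in\n_+$ and $h\in\h$, the operators $x_{(-r)}$ and $(c_h)_{(-r)}$ raise the weight in $M_\varnothing$. So
$(\epsilon\ot\mathrm{id})\circ w_\varnothing$ vanishes on $x[-r]V(\g)$ and, by \eqref{cy}, commutes with left multiplication by $h[-r]$.
It also vanishes on nonempty monomials in $t^{-1}\n_-[t^{-1}]$, since these have nonzero $T$-weight. The claim follows from the
Poincar\'e--Birkhoff--Witt theorem.

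The last assertions follow from (i), (ii), Lemma~\ref{lem:wak}(ii) and Lemma~\ref{lem:filt}(i).
\end{proof}

\subsection{Reduction to Levi subgroups}

The group $L_\Th$ has the same algebra $\Pi$ as $G$. We keep the notation $\f$ and $\m$ for its Harish-Chandra and Miura homomorphisms.

\begin{prop}\label{prop:levi}
Let $\La$ be a subring of $\QQ$, and let $\Fc$ be admissible over all residue fields of $\La$. Then for every $\La$-algebra $R$ we have
\[
\f\big(\z_R(\widehat\g)\big)=\bigcap_{\Th\in\Fc}\f\big(\z_R(\widehat\lgot_\Th)\big)\qquad\text{and}\qquad
\m\big(\Wc_R(\check G)\big)=\bigcap_{\Th\in\Fc}\m\big(\Wc_R(\check L_\Th)\big).
\]
\end{prop}

\begin{proof}
Let $v\in\z_R(\widehat\g)$. By Lemmas~\ref{lem:wak}(ii) and \ref{lem:inv}(i), we have $w_\Th(v)=1\ot v_\Th$ with $v_\Th\in\z_R(\widehat\lgot_\Th)$.
By Lemmas~\ref{lem:wak}(iii) and \ref{lem:inv}, we have $\f(v)=\f(v_\Th)$.

Conversely, suppose that $\varphi=\f(v_\Th)$ with $v_\Th\in\z_R(\widehat\lgot_\Th)$ for all $\Th\in\Fc$. Then $1\ot\varphi\in(A_\varnothing)_R$ is the image of
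$1\ot v_\Th\in(A_\Th)_R$ for each $\Th$. By Lemma~\ref{lem:filt}, there is $v\in V(\g)_R$ with $w_\varnothing(v)=1\ot\varphi$, and then $w_\Th(v)=1\ot v_\Th$.
Since $w_\Th$ is injective and equivariant, $v$ is fixed by $JL_\Th$.

The stabilizer of $v$ therefore contains $JT$, the arcs of the simple root subgroups, and
representatives of the simple reflections. So it contains the arcs of all root subgroups, and hence $J(N_-TN_+)$. The stabilizer is closed, and this open
subscheme is schematically dense in $(JG)_R$. Thus $v\in\z_R(\widehat\g)$, and $\f(v)=\varphi$ by Lemma~\ref{lem:inv}(ii).

For opers we use \eqref{opmaps}. The restriction of $F\in\Wc_R(\check G)$ to $\Op_\Th$ lies in $\Wc_R(\check L_\Th)$ and has the same Miura image.
Conversely, let $\varphi=\m(F_\Th)$ with $F_\Th\in\Wc_R(\check L_\Th)$ for all $\Th\in\Fc$. The function $1\ot\varphi$ on $J\check N_+\times\Op_\varnothing$ is the pull-back
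of each $1\ot F_\Th$. By Lemma~\ref{lem:filt}, it is the pull-back of a function $F$ on $\Op$. Pull-back is injective and $J\check N_+$-equivariant,
so $F$ is invariant. Clearly, $\m(F)=\varphi$.
\end{proof}

\subsection{Completion of the proof}

We have shown that $\f$ and $\m$ are injective over every ring. They preserve the weight and commute with translations, so only the equality of the images remains.
Put $\La=\ZZ[1/2]$ if $G$ has a factor of type $F_4$ or $G_2$, and $\La=\ZZ$ otherwise.

\subsubsection*{Case of connected centre, with $R$ a $\La$-algebra.}

Apply Proposition~\ref{prop:levi} to the family $\Fc_0$ of Sec.~\ref{subsec:gs}. Each Levi subgroup $L_\Th$ with $\Th\in\Fc_0$ satisfies the assumptions of
Proposition~\ref{prop:slice}. So the two intersections agree term by term. (If $G$ is a torus, both images are $\Pi_R$.)

\subsubsection*{Case of arbitrary centre, with $R$ a $\La$-algebra.}

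Let $Z$ be the centre of $G$, and put $G'=(G\times T)/Z$. This group has connected centre, the same derived group as $G$, and contains $G$
as a normal subgroup whose quotient is a torus. We mark the objects attached to $G'$ with a prime.

We claim that
\begin{equation}\label{ext}
\z_R(\widehat\g)=\z_R(\widehat\g')\cap V(\g)_R.
\end{equation}
This needs an argument, since the arcs of $G$ and of the centre of $G'$ need not generate $JG'$. Let $v\in\z_R(\widehat\g)$, and regard it as an element of $V(\g')_R$.
By Lemma~\ref{lem:inv}(i), its Wakimoto image lies in $1\ot\Pi'_R$, where $JT'$ acts trivially. So $v$ is fixed by $JT'$. It is then fixed by
the arcs of the big cell of $G'$, and hence by $JG'$. This proves \eqref{ext}.

Let $\cgot$ be the annihilator of $\g$ in $(\g')^*$. It is also the kernel of $(\h')^*\to\h^*$, and it is fixed by $\check G'$.
The additive group $J\cgot$ acts on $\widehat\g'$ by $x\mapsto x+\Res\langle c,x\rangle$, and hence on $V(\g')$. It acts on $\Op'$ by $b\mapsto b-c$.
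These actions commute with those of $JG'$ and $J\check N_+$, and their invariants are $V(\g)_R$ and $\Oc(\Op)_R$, respectively.

Under $\f$ and $\m$, both actions correspond to the translations of $J(\h')^*$. Taking $J\cgot$-invariants in the isomorphism for $G'$ and using \eqref{ext},
we obtain the isomorphism for $G$.

\subsubsection*{Case where $2$ is not a zero divisor in $R$.}

The theorem is now known for $R'=R[1/2]$, which contains $R$. Suppose that $v\in\z_{R'}(\widehat\g)$ and $\f(v)\in\Pi_R$.
Then $w_\varnothing(v)=1\ot\f(v)$ lies in $(A_\varnothing)_R$. The cokernel of $w_\varnothing$ is flat over $\ZZ$, so $v\in V(\g)_R$, and hence $v\in\z_R(\widehat\g)$.
The same argument applies to \eqref{opmaps}. Thus both images over $R$ equal the intersection of $\Pi_R$ with the common image over $R'$.
This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{remark}
Over $\CC$ the one-element subsets form an admissible family in every type. So Proposition~\ref{prop:levi} reduces the Feigin--Frenkel theorem itself to $\mathfrak{sl}_2$.
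There the quadratic Segal--Sugawara vector has the image $\frac14h[-1]^2-\frac12h[-2]$, in agreement with \eqref{gauge}. This confirms the sign in the definition of $\m$.
\end{remark}

\begin{remark}
For $F_4$ and $G_2$ in characteristic two, some class of parallel roots has full rank, so every admissible family contains $I$.
The dimension count of Proposition~\ref{prop:slice} is not available either, since the maps \eqref{slicemaps} are not all injective.
This is why our argument does not reach these two cases.
\end{remark}

\appendix

\section{Structure constants}

\begin{lemma}\label{lem:const}
Under the assumptions of Proposition~\ref{prop:slice}, the maps \eqref{slicemaps} are split injective over $\La$.
\end{lemma}

\begin{proof}
For $j=0$, both maps take the simple root vectors to the elements $\pm\al_i\in\h^*$. These form a basis of a direct summand, since the centre is connected.
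This settles type $A_1$.

Let $j\geqslant1$. In both maps, the matrix entry for roots $\gamma$ of height $j+1$ and $\delta$ of height $j$ vanishes unless $\gamma-\delta$ is simple.
Recall that $[e_\al,e_\beta]=\pm(r+1)e_{\al+\beta}$ whenever $\al+\beta$ is a root, where $r$ is maximal with $\beta-r\al$ a root.
So if $\gamma-\delta$ is simple, then the entry of the first map is $\pm1$ when $2\gamma-\delta$ is not a root of $\check G$. The entry of the second map is $\pm1$
when $\gamma+\delta$ is not a root of $G$.

Let $G$ have type $B_n$, so that $\check G$ has type $C_n$. Let $\eta_1,\eta_2,\dots$ denote the sequence
\[
\ve_1,\dots,\ve_n,0,-\ve_n,\dots,-\ve_1\quad\text{for $B_n$},\qquad\ve_1,\dots,\ve_n,-\ve_n,\dots,-\ve_1\quad\text{for $C_n$}.
\]
In both types the positive roots are the $\eta_a-\eta_b$ with $a<b$ and $a+b\leqslant2n+1$, and the height is $b-a$.
Index the roots of a given height by $a$.

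For $\gamma=\eta_a-\eta_b$ of height at least two, only the roots $\delta$ with the indices $a$ and $a+1$ can give nonzero entries.
Take $\delta=\eta_a-\eta_{b-1}$. In type $B_n$, the vector $\gamma+\delta$ has the coefficient $2$ at $\ve_a$, so it is not a root.
In type $C_n$, the vector $2\gamma-\delta=\eta_a+\eta_{b-1}-2\eta_b$ is not a root either: the absolute values of its coordinates add up to $4$.
Hence each matrix has a maximal square submatrix which is triangular with the diagonal entries $\pm1$.

In type $G_2$, let $\al$ be the short and $\beta$ the long simple root. There is one root of each height from $2$ to $5$, namely
$\al+\beta$, $2\al+\beta$, $3\al+\beta$ and $3\al+2\beta$. For $\gamma=\al+\beta$, we get the entry $\pm1$ by taking $\delta=\al$ in the first map and $\delta=\beta$ in the second.
For the other three roots, the entries are $\pm2$, $\pm1$ and $\pm1$ in both maps. All of these are units of $\ZZ[1/2]$.
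\end{proof}

\begin{thebibliography}{99}

\bibitem{afo}
M.~Aganagic, E.~Frenkel and A.~Okounkov, \emph{Quantum $q$-Langlands correspondence}, Trans. Moscow Math. Soc. {\bf79} (2018), 1--83.

\bibitem{atv}
T.~Arakawa, L.~Topley and J.~J.~Villarreal, \emph{The centre of the modular affine vertex algebra}, arXiv:2305.17765.

\bibitem{aw}
T.~Arakawa and W.~Wang, \emph{Modular affine vertex algebras and baby Wakimoto modules}, arXiv:1503.00395.

\bibitem{bd}
A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem{dl}
G.~Dhillon and I.~Losev, \emph{Affine Harish-Chandra center in positive characteristic}, arXiv:2609.23560.

\bibitem{ds}
V.~G.~Drinfeld and V.~V.~Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. {\bf30} (1985), 1975--2036.

\bibitem{ff}
B.~Feigin and E.~Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Int. J. Mod. Phys. A {\bf7}, Suppl. 1A (1992), 197--215.

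\bibitem{f}
E.~Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem{g}
N.~Genra, \emph{Screening operators and parabolic inductions for affine $\mathcal W$-algebras} (with an appendix by S.~Nakatsuka), arXiv:1806.04417.

\bibitem{k}
B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. {\bf85} (1963), 327--404.

\bibitem{m}
A.~Molev, \emph{Sugawara operators for classical Lie algebras}, Mathematical Surveys and Monographs 229, AMS, 2018.

\bibitem{mm}
A.~Molev and E.~Mukhin, \emph{Yangian characters and classical $\mathcal W$-algebras}, in: Conformal field theory, automorphic forms and related topics, Springer, 2014, 287--334.

\bibitem{mnr}
A.~Molev, M.~Nurcombe and E.~Ragoucy, \emph{Harish-Chandra images of orthosymplectic Sugawara operators and Casimir elements}, arXiv:2607.06926.

\bibitem{ri}
A.~Riesen, \emph{Interpolating Feigin--Frenkel duality at the critical level to matrices of complex size}, arXiv:2505.10439.

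\bibitem{sp}
T.~A.~Springer, \emph{Some arithmetical results on semi-simple Lie algebras}, Publ. Math. IH\'ES {\bf30} (1966), 115--141.

\bibitem{ss}
T.~A.~Springer and R.~Steinberg, \emph{Conjugacy classes}, in: Seminar on algebraic groups and related finite groups, Lecture Notes in Math. 131, Springer, 1970, 167--266.

\end{thebibliography}

\end{document}
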